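# The geometry of the Lamé equation of large index: Amoebas and solvability of the mean field equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study on which flat tori the mean field equation $\Delta u+e^u=8\pi n\delta_0$ is solvable, or equivalently where the pre-modular forms of the Lamé equation vanish. For large $n$ the answer is a lattice point condition. On compact sets of non-rectangular tori, outside a subset of area $O(n^{-1}\log^3n)$, the number of even solutions equals the number of lattice points in an explicit affine image of the truncated amoeba of a line. Consequently, on almost every torus this number has a limiting distribution in $n$, with mean exactly $1/2$, and the equation is solvable for a set of $n$ of density strictly between $0$ and $1/2$. We also prove a converse to the nonexistence theorem for rectangular tori. Apart from a discrete set of tori defined over $\overline{\mathbb Q}$, every non-rectangular torus carries solutions for infinitely many $n$, even when fixed sources are added at the half periods.

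## 1. Introduction

For $\tau$ in the upper half plane $\mathbb H$ we write $\Lambda_\tau=\mathbb Z+\mathbb Z\tau$ and $E_\tau=\mathbb C/\Lambda_\tau$, and $\wp$ denotes the Weierstrass function of $\Lambda_\tau$. We put $\omega_0=0$, $\omega_1=1$, $\omega_2=\tau$, $\omega_3=1+\tau$. The hyperbolic distance and area on $\mathbb H$ are $d$ and $dA$. The index $j$ runs over $1,2,3$ and is read modulo $3$.

Our subject is the mean field equation
$$\Delta u+e^u=8\pi\sum_{l=0}^3n_l\delta_{\omega_l/2}\quad\text{on }E_\tau,\qquad n_l\in\mathbb Z_{\ge0},\tag{1.1}$$
and above all its basic case
$$\Delta u+e^u=8\pi n\delta_0\quad\text{on }E_\tau,\qquad n\ge1.\tag{1.2}$$
A solution of (1.1) is the same thing as a metric $\frac12e^u|dz|^2$ of curvature $1$ with cone angles $2\pi(2n_l+1)$. The parameters are critical, so there is no a priori bound, and solvability depends on $\tau$.

Chai, Lin and Wang [CLW] showed that the solutions of (1.2) form one-parameter families, each containing exactly one even solution. Let $N_n(\tau)$ be the number of even solutions. It is also the number of $B$ for which the Lamé equation
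$$\psi''=[n(n+1)\wp(z)+B]\psi\tag{1.3}$$
has unitary monodromy. Lin and Wang [LW2] constructed pre-modular forms $Z^n_{r,s}(\tau)$ such that (1.2) is solvable exactly when $Z^n_{r,s}(\tau)=0$ for some $(r,s)\in\mathbb R^2\setminus\frac12\mathbb Z^2$. Chen, Kuo and Lin [CKL] extended this to even solutions of (1.1). The following is known about $N_n$.

- $N_1\le1$ [LW1], and the set where $N_1=1$ is described in [BE, CKLW].
- $N_n=0$ on rectangular tori [CL1].
- The moduli space of all solutions, and the Lin–Wang curves that bound it, are described topologically in [EMP, EGMP].
- Chen and Lin [CL2] recently proved $N_n\le n$, with equality attained for $n=2,3$.

These results leave open the question behind [CKL]: *which tori carry a solution?* They do not say how large $N_n$ usually is, or whether a given non-rectangular torus carries a solution for any $n$ at all. We answer this question asymptotically in $n$.

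Let
$$\mathcal D=\{\tau\in\mathbb H:\ -1<\operatorname{Re}\tau<0,\ |\tau+\tfrac12|>\tfrac12\}.$$
The translates of this ideal triangle under $PSL(2,\mathbb Z)$ are the components of the set of non-rectangular tori. So it is enough to consider $\tau\in\mathcal D$.

By Strebel's theorem [St, §23], there is a unique $b\in\mathbb C$ such that the closed horizontal trajectories of
$$q=-\pi^{-2}(\wp(z)+b)\,dz^2$$
around $0$ fill the complement of a graph and of $0$. For $\tau\in\mathcal D$ this graph has three edges $\ell_1,\ell_2,\ell_3$. We label them so that a vertical trajectory through $\ell_j$ closes up at $0$ with period $\pm\omega_j$ (see Lemma 3.2). With $\sigma$ the arc length of $q$, put
$$x_j(\tau)=\int_{\ell_j}d\sigma,\qquad \varpi_j(\tau)=\int_{\ell_j}\Big(\frac{dz}{d\sigma}\Big)^2d\sigma .$$
Then $x_1+x_2+x_3=1$, and $\operatorname{Re}\varpi,\operatorname{Im}\varpi$ form a basis of the plane $V=\{y\in\mathbb R^3:y_1+y_2+y_3=0\}$. Define a linear map $J_\tau:V\to V$ by
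$$J_\tau(\operatorname{Re}\varpi)=\operatorname{Im}\varpi,\qquad J_\tau(\operatorname{Im}\varpi)=-\operatorname{Re}\varpi .$$
We equip $V$ with the norm $|y|=\max|y_j|$ and the area $dy_1dy_2$. The map $J_\tau$ preserves area.

Let $\mathcal A\subset V$ be the set of vectors
$$y_j=\frac1\pi\log\frac{\lambda_{j+1}}{\lambda_{j+2}},\tag{1.4}$$
where $\lambda_1,\lambda_2,\lambda_3$ are the sides of a nondegenerate Euclidean triangle. Up to a linear map, $\mathcal A$ is the interior of the amoeba of a complex line. For $R\le\infty$ put $\mathcal A_R=\{y\in\mathcal A:|y|<R\}$.

The torus $\mathbb T=\{\theta\in\mathbb R^3/\mathbb Z^3:\sum\theta_j=0\}=V/(V\cap\mathbb Z^3)$ has area $1$. For $\theta\in\mathbb T$ define
$$\mathcal M^R_\tau(\theta)=\#\{p\in J_\tau\mathcal A_R:\ p\equiv\theta \bmod \mathbb Z^3\},\qquad \mathcal M_\tau=\mathcal M_\tau^\infty,$$
and let
$$\theta_n(\tau)=(n+\tfrac12)\,x(\tau)-(\tfrac12,\tfrac12,\tfrac12)\in\mathbb T .$$

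**Theorem 1.1.** *For every compact set $K\subset\mathcal D$,*
$$\int_K\big|N_n(\tau)-\mathcal M_\tau^{\log n}(\theta_n(\tau))\big|\,dA=O\Big(\frac{\log^3n}{n}\Big)\quad\text{as }n\to\infty .$$
*In particular, these two integers are equal on $K$ outside a set of area $O(n^{-1}\log^3n)$.*

Thus solvability is governed by the orbit of a rotation of $\mathbb T$. Let $P_m(\tau)$ be the area of $\{\theta\in\mathbb T:\mathcal M_\tau(\theta)=m\}$.

**Theorem 1.2.**

(a) *For almost every $\tau\in\mathcal D$ and every $m\ge0$, the set $\{n:N_n(\tau)=m\}$ has natural density $P_m(\tau)$. Moreover*
$$\lim_{X\to\infty}\frac1X\sum_{n\le X}N_n(\tau)=\frac12 .$$

(b) *For every compact $K\subset\mathcal D$ and every $m\geq 0$, as $n\to\infty$,*
$$\int_KN_n\,dA\to\frac12\int_KdA,\qquad \int_{K\cap\{N_n=m\}}dA\to\int_KP_m\,dA .$$

(c) *For every $\tau\in\mathcal D$ we have $\frac12<P_0(\tau)<1$, and $P_m(\tau)>0$ for infinitely many $m$.*

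So a typical torus has half a solution on average. It has none for most $n$, and yet $N_n(\tau)$ is unbounded.

The next theorem concerns individual tori and allows four sources.

**Theorem 1.3.** *There is a set $\mathcal X\subset\mathcal D$ without accumulation points in $\mathcal D$, consisting of tori defined over $\overline{\mathbb Q}$, such that the following hold for any fixed $n_1,n_2,n_3\ge0$.*

(a) *If $\tau\in\mathcal D\setminus\mathcal X$, then the set of $n_0$ for which (1.1) has an even solution is infinite and has bounded gaps.*

(b) *If $1,x_1(\tau),x_2(\tau)$ are linearly independent over $\mathbb Q$, then the number of even solutions of (1.1) is unbounded as $n_0\to\infty$.*

In particular, a torus with transcendental modular invariant is rectangular if and only if (1.2) is unsolvable on it for every $n$. Our method also locates the zeros of the pre-modular forms; see Corollary 3.5.

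**Remark 1.4.** By [CKL, Theorem 3.2], Theorems 1.1 and 1.2 also count the even solutions of (1.1) for $(n_0,\dots,n_3)=(\frac n2-1,\frac n2,\frac n2,\frac n2)$ with $n$ even, and $(\frac{n+1}2,\frac{n-1}2,\frac{n-1}2,\frac{n-1}2)$ with $n$ odd. For other sources we prove only Theorem 1.3. We do not know whether $\mathcal X$ can be taken empty.

The proof cuts a solution into hemispheres. This decomposition is essentially the description of spherical tori with odd cone angle in [EMP]; see also [EGMP]. It exhibits the torus as two ideal triangles joined by three strips, whose widths are odd integers and whose shears range over $2\mathcal A$. That wide grafted surfaces resemble flat ones is a known principle [Gu], related to the WKB analysis of shear coordinates [GMN]. We need it with error $O(n^{-2})$, because the solvability region has structure on the scale $1/n$.

Section 2 parametrizes the even solutions for every $n$. Section 3 finds the asymptotics of their moduli, and Section 4 proves Theorems 1.1–1.3. The quasiconformal estimate behind Section 3 is proved in Appendix A.

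## 2. Parametrization of even solutions

From now on $\nu=2n+1$. We use the following known facts.

(i) [CLW] For an even solution $u$ of (1.2) there are a meromorphic function $f$ on $\mathbb C$ and a nontrivial character $\chi:\Lambda_\tau\to U(1)$ such that
$$e^u=\frac{8|f'|^2}{(1+|f|^2)^2},\qquad f(z+\omega)=\chi(\omega)f(z),\qquad f(-z)=\frac1{f(z)} .$$
The function $f$ has local degree $\nu$ at the lattice points and no other critical points. Two developing maps of $u$ differ by a rotation of the sphere, and a nontrivial group of coaxial rotations determines its axis. Hence $\Gamma=\{|f|=1\}$ depends only on $u$.

(ii) [CL1] Equation (1.2) has no solution on a rectangular torus.

(iii) [Ah] If two marked tori are related by a $Q$-quasiconformal map, their moduli satisfy $d(\tau,\tau')\le\log Q$. The modulus depends holomorphically on the Beltrami coefficient.

**Two families of tori.** Let $\mathcal T$ be an ideal hyperbolic triangle in the unit disc of the $f$-plane, with vertices $v_1,v_2,v_3$ in counterclockwise order. Side $j$ runs from $v_{j+1}$ to $v_{j+2}$. Let $L_j$ be the Möbius map taking $v_j,v_{j+1},v_{j+2}$ to $1,\infty,0$. Define a coordinate $w_j$ near side $j$ by
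$$L_j(f)=ie^{\pi iw_j}.\tag{2.1}$$
The side is the imaginary axis, oriented upward, and $\mathcal T$ lies to its left. Let $\mathcal T'$ be a second copy of $\mathcal T$, with coordinates $w_j'$.

Take $\xi\in\mathbb C^3$ with $\operatorname{Re}\xi_j>0$, and consider the three strips $\{0\le\operatorname{Re}w_j\le\operatorname{Re}\xi_j\}$. On them put $w_j'=\xi_j-w_j$.

- The surface $\Sigma(\xi)$ is obtained by attaching strip $j$ to side $j$ of $\mathcal T$ through $w_j$, and to side $j$ of $\mathcal T'$ through $w'_j$.
- The surface $\Sigma^0(\xi)$ is obtained from the strips alone. For $t\ge0$ we glue $w_j=it$ to $w_{j+1}=-it$, and $w'_j=it$ to $w'_{j+1}=-it$.

On $\Sigma^0(\xi)$ the forms $dw_j^2$ define a quadratic differential with two simple zeros. For real $\xi=x$, the surface $\Sigma^0(x)$ is a half-infinite cylinder whose boundary is cut into six arcs, with opposite arcs of length $x_j$ glued together. So it is a once-punctured torus. The quasiconformal maps in Lemmas 2.1 and 2.2 show that the same is true of every $\Sigma^0(\xi)$ and $\Sigma(\xi)$.

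An upward vertical line in strip $j$ closes up at the puncture to a cycle $\gamma_j$. We have $\gamma_1+\gamma_2+\gamma_3=0$, and $(\gamma_1,\gamma_2)$ is a positive basis of homology. Identify cycles with periods, and denote the modulus $\gamma_2/\gamma_1\in\mathbb H$ by $\mathcal G(\xi)$ for $\Sigma(\xi)$ and by $\mathcal F(\xi)$ for $\Sigma^0(\xi)$. Clearly $\mathcal F(c\xi)=\mathcal F(\xi)$ for $c>0$.

Let $\Pi$ be $\mathcal T$ with the three half planes $\{\operatorname{Re}w_j\ge0\}$ attached. Let $\Pi^0$ consist of these half planes glued directly, as in $\Sigma^0$. Both have a rotation of order three. On $\Pi^0$ we write $|w|$ for the flat distance to the cone point.

**Lemma 2.1.** *There is a quasiconformal homeomorphism $h:\Pi^0\to\Pi$ which commutes with the rotation, is the identity where $\operatorname{Re}w_j\ge\frac14$, and has Beltrami coefficient $O(e^{-\pi|w|})$. Hence, if all $\operatorname{Re}\xi_j\ge1$, two copies of $h$ give a marked map $h:\Sigma^0(\xi)\to\Sigma(\xi)$ whose dilatation is bounded independently of $\xi$.*

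*Proof.* Use a Möbius coordinate $g$ in which the vertices are $0,1,\infty$. The two half planes that meet at $\infty$ have coordinates $w,\tilde w$ with $g=ie^{\pi iw}$ and $g=1+ie^{-\pi i\tilde w}$. In $\Pi^0$ the coordinate $w$ continues across their common ray as $-\tilde w$.

On the half strip $w=a-it$, $|a|\le\frac14$, $t\ge t_0$, define $h$ by
$$g=ie^{\pi iw}+\beta(a),$$
where $\beta$ is smooth, equal to $1$ near $-\frac14$ and to $0$ near $\frac14$. In the coordinate $(\pi i)^{-1}\log(g/i)$ this is the identity up to $O(e^{-\pi t})$ in $C^1$. So for large $t_0$ it is a diffeomorphism with the stated Beltrami coefficient, and it matches the identity on both sides.

Rotate this definition to the other two vertices. Then extend $h$ equivariantly and quasiconformally over the remaining compact, piecewise smooth disc. ∎

**Lemma 2.2.** *The maps $\mathcal F$ and $\mathcal G$ are holomorphic. Moreover $d(\mathcal G(\xi),\mathcal G(\xi^*))\le\max_jd(i\xi_j,i\xi^*_j)$.*

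*Proof.* Map strip $j$ for $\xi^*$ onto strip $j$ for $\xi$ by $a\xi_j^*+it\mapsto a\xi_j+it$, $0\le a\le1$. This respects the gluings. Its Beltrami coefficient is $(\xi_j-\xi_j^*)/(\xi_j+\overline{\xi_j^*})$. Now apply (iii). ∎

**Lemma 2.3.**

(a) *The set $\mathcal A$ is open and connected, and has area $\frac12$. The area of $\mathcal A\setminus\mathcal A_R$ is $O(e^{-\pi R})$.*

(b) *For $\varepsilon\le1\le R$, the $\varepsilon$-neighborhood of $\partial\mathcal A_R$ has area $O(\varepsilon R)$.*

(c) *The set $\mathcal A$ contains the closed rays spanned by $(0,1,-1)$ and its cyclic permutations. Hence it meets every line in $V$.*

*Proof.* We follow [Pa] for the area. Take $\lambda_j=\sin\alpha_j$, where $\alpha_j$ are the angles of the triangle. This parametrizes $\mathcal A$ bijectively by $\{\alpha_j>0,\ \sum\alpha_j=\pi\}$. The Jacobian has absolute value
$$\pi^{-2}\sum_j\cot\alpha_j\cot\alpha_{j+1}=\pi^{-2}.$$
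If $|y|\ge R$, the smallest angle is at most $\frac\pi2e^{-\pi R}$. This proves (a).

The boundary of $\mathcal A$ consists of the three convex curves $\lambda_j=\lambda_{j+1}+\lambda_{j+2}$, which gives (b).

The rays in (c) come from the triangles $(e^{-\pi t},1,1)$, $t\ge0$, and their permutations. Their directions span $V$ and sum to zero, so every nonzero linear form takes all real values on their union. ∎

Let $\mathcal K_n$ be the set of triples of positive odd integers with sum $\nu$. It has $n(n+1)/2$ elements.

**Theorem 2.4.** *For all $k\in\mathcal K_n$ and $y\in\mathcal A$ we have $\mathcal G(k+2iy)\in\mathcal D$. For $\tau\in\mathcal D$, the even solutions of (1.2) correspond bijectively to the pairs $(k,y)\in\mathcal K_n\times\mathcal A$ with*
$$\mathcal G(k+2iy)=\tau .$$
*The vector $y$ is given by (1.4) with $\lambda_j=|\chi(\omega_j)-1|$.*

*Proof.* **Step 1.** Let $u$ be an even solution on any torus. The metric $\frac12e^u|dz|^2$ is periodic, hence complete, and it is the pull-back of the round metric by $f$. All critical points of $f$ lie on $\Gamma$. So $f$ maps each component of $\mathbb C\setminus\Gamma$ isometrically onto an open hemisphere. We call these components faces and color them by the sign of $\log|f|$. A face is bounded, so it embeds in $E_\tau$. Its corners are lattice points.

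Every face has at least two corners. Otherwise its single side is a Jordan curve of length $2\pi$, which is then also the whole boundary of the adjacent face. This is impossible, since both faces are bounded.

On $E_\tau$ the graph $\Gamma$ therefore has one vertex of valence $2\nu$, $\nu$ edges and $\nu-1$ faces. So the sum over all faces of (number of corners $-\,2$) equals $2$. The involution $z\mapsto-z$ exchanges the colors. Hence there are exactly two triangles $T$ and $-T$, of opposite colors, and all other faces are bigons.

Since $E_\tau\setminus\{0\}$ is connected, the bigons form three chains joining sides of the triangles. Collapsing the bigons gives a one-vertex triangulation of the torus, which must be the standard one. So each chain joins $T$ to $-T$. The colors show that each chain has an even number of bigons, hence an odd number of edges.

Lift $T$ to $\mathbb C$ and label its corners $z_1,z_2,z_3$ counterclockwise. Replacing $f$ by $1/f$ if necessary, assume that $f(T)$ is the unit disc. Put
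$$v_j=f(z_j),\qquad \gamma_j=z_{j+2}-z_{j+1},\qquad \lambda_j=|v_{j+1}-v_{j+2}|=|\chi(\gamma_j)-1| .$$
Let $k_j$ be the number of edges in the chain starting at side $j$. Then $k\in\mathcal K_n$. The $\gamma_j$ are distinct, so this chain ends at the triangle $\iota(T)$, where $\iota(z)=z_{j+1}+z_{j+2}-z$.

In the coordinate (2.1), $T$ is the union of the ideal triangle $\mathcal T$ and three strips of width $\frac12$. Each bigon is a strip of width $1$. On the chain we have $w_j'=w_j\circ\iota$, and $f\circ\iota=v_{j+1}v_{j+2}/f$. The Möbius map $f\mapsto v_{j+1}v_{j+2}/f$ exchanges $v_{j+1}$ and $v_{j+2}$. Therefore
$$L_j(f)\,L_j(f\circ\iota)=L_j\Big(\frac{v_{j+1}v_{j+2}}{v_j}\Big)=\frac{v_{j+2}}{v_{j+1}}\,\frac{(v_j-v_{j+1})^2}{(v_j-v_{j+2})^2}=\frac{\lambda_{j+2}^2}{\lambda_{j+1}^2}.$$
Thus $w_j+w_j'$ is a constant $\xi_j$, with $\operatorname{Re}\xi_j=k_j$ and $e^{\pi i\xi_j}=-\lambda_{j+2}^2/\lambda_{j+1}^2$. This means that $\xi=k+2iy$ with $y$ as in (1.4). We have shown that $E_\tau\setminus\{0\}\cong\Sigma(k+2iy)$ and $\gamma_2/\gamma_1=\mathcal G(k+2iy)$.

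**Step 2.** Conversely, let $(k,y)$ be given. The vector $y$ determines a counterclockwise triangle inscribed in the unit circle, up to rotation. Let $a_1,a_2,a_3$ be the arcs it cuts off. Take two hemispheres with boundary arcs $a_1,a_2,a_3$. Join their $j$-th arcs by a chain of $k_j-1$ hemispheres, each with two arcs $a_j$ and $2\pi-a_j$, gluing isometrically.

The result is a spherical torus with one cone point, of angle $2\pi\nu$. Exchanging the two triangles gives an orientation-preserving isometric involution which fixes the cone point. So we obtain an even solution. The faces can be two-colored, so the holonomy consists of rotations about the poles. It is nontrivial because the $v_j$ are distinct. By (i), $\Gamma$ is the graph we started from. Hence Steps 1 and 2 are mutually inverse for solutions with a labeled triangle.

**Step 3.** Fix $k$. The set $\mathcal G(k+2i\mathcal A)$ is connected, and by (ii) it contains no rectangular torus. So it lies in one translate $\mathcal D'$ of $\mathcal D$.

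Take $y=t(0,1,-1)$. In $\Sigma^0(k+2iy)$ the rectangles $\{0<\operatorname{Im}w_2<2t\}$ and $\{-2t<\operatorname{Im}w_3<0\}$ form a flat cylinder. It has height $2t$ and circumference $k_2+k_3$, and its core is homologous to $\pm\gamma_1$. Therefore $\operatorname{Im}\mathcal F\to\infty$ as $t\to\infty$, and by Lemma 2.1 also $\operatorname{Im}\mathcal G\to\infty$. So $\infty$ is a vertex of $\mathcal D'$. By cyclic symmetry so are $0$ and $-1$, and $\mathcal D'=\mathcal D$.

Finally let $\tau\in\mathcal D$. The bases of $\Lambda_\tau$ with ratio in $\mathcal D$ are $\pm(1,\tau)$, $\pm(\tau,-1-\tau)$ and $\pm(-1-\tau,1)$. So among the six labelings of a solution, exactly one has $(\gamma_1,\gamma_2)=(1,\tau)$. This gives the bijection. ∎

## 3. Asymptotics of the moduli

The following estimate is proved in Appendix A. It is uniform in the shears $\operatorname{Im}\xi_j$.

**Theorem 3.1.** *There is an absolute constant $C$ such that, whenever $\varrho=\min_j\operatorname{Re}\xi_j\ge1$,*
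$$d(\mathcal G(\xi),\mathcal F(\xi))\le C\varrho^{-2}.$$

Let $S=\{x\in\mathbb R^3:x_j>0,\ \sum x_j=1\}$.

**Lemma 3.2.** *The map $\mathcal F$ restricts to a real analytic diffeomorphism $S\to\mathcal D$, with inverse $\tau\mapsto x(\tau)$. The vectors $\operatorname{Re}\varpi,\operatorname{Im}\varpi$ form a basis of $V$, and*
$$d\mathcal F_x(iy)=d\mathcal F_x(J_\tau y)\qquad\text{for }y\in V,\ \tau=\mathcal F(x).\tag{3.1}$$

*Proof.* The Strebel graph of a once-punctured torus comes from a hexagon or a square by gluing opposite sides. So the torus with its differential $q$ is $\Sigma^0(x)$, where either $x\in S$ or exactly one $x_j$ vanishes. In the second case, reflect the half cylinder in the vertical lines through the midpoints of two opposite sides. This is an anticonformal map which acts diagonally on an integral basis of homology. So the torus is rectangular.

Hence every non-rectangular torus is some $\Sigma^0(x)$ with $x\in S$. The uniqueness of $q$ shows that $\mathcal F$ is injective on $S$.

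Fix $x\in S$, with corresponding $(\tau,b)$. For $(\tau',b')$ nearby, the six vertical rays from the zeros of $q'=-\pi^{-2}(\wp(z|\tau')+b')dz^2$ still tend to the pole. So they cut the torus into three strips (see [BS, §3]), and the torus is $\Sigma^0(\xi)$. Here $\xi_j$ is the integral of $\sqrt{q'}$ between the zeros along a path near $\ell_j$. The vector $\xi$ is holomorphic in $(\tau',b')$. The residue at $0$ gives $\sum\xi_j=1$, and by construction
$$\mathcal F(\xi(\tau',b'))=\tau' .$$
At $(\tau,b)$ we have $\partial\xi/\partial b'=-\varpi/(2\pi^2)$. Therefore $\varpi\in V\otimes\mathbb C$ and $d\mathcal F_x(\varpi)=0$, while $d\mathcal F_x$ does not vanish on $V\otimes\mathbb C$.

The form $dz^2/\sqrt q$ is a nonzero holomorphic differential on the double cover of $E_\tau$ branched at the zeros of $q$. The lifted graph carries the homology of this cover, so all periods are integer combinations of the $\varpi_j$. The periods of a nonzero holomorphic differential cannot lie on one real line through $0$. Hence $\operatorname{Re}\varpi$ and $\operatorname{Im}\varpi$ are independent.

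It follows that the kernel of $d\mathcal F_x$ on $V\otimes\mathbb C$ is $\mathbb C\varpi$, which contains no nonzero real vector. So $\mathcal F|_S$ is a local diffeomorphism. The relation $d\mathcal F_x(\varpi)=0$ gives (3.1) on the basis $\operatorname{Re}\varpi,\operatorname{Im}\varpi$.

It remains to find the image. Choose $k\in\mathcal K_n$ with $k/\nu\to x$. Theorems 2.4 and 3.1 give $\mathcal F(x)=\lim\mathcal G(k)\in\overline{\mathcal D}$. Since $\mathcal F|_S$ is open, $\mathcal F(S)\subset\mathcal D$. Every $\tau\in\mathcal D$ is equivalent to a point of $\mathcal F(S)$, and the stabilizer of $\mathcal D$ acts by cyclic relabeling. So $\mathcal F(S)=\mathcal D$. ∎

We write $J_x$ for $J_{\mathcal F(x)}$. It depends smoothly on $x$. The next lemma treats the case of a narrow strip, where Theorem 3.1 is too weak.

**Lemma 3.3.** *Along a sequence $n\to\infty$, let $k\in\mathcal K_n$ and $y\in V$ satisfy $|y|\le\log n$ and $k/\nu\to x\in\partial S$. Then the points $\mathcal G(k+2iy)$ have no limit point in $\mathcal D$.*

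*Proof.* Put $\xi=k+2iy$. For an integral cohomology class $c$ of a torus, let $\|c\|^2$ be the infimum of the Dirichlet energies of maps to $\mathbb R/\mathbb Z$ in the class $c$. This is a positive quadratic form of determinant $1$, and it determines the modulus. Points have zero capacity, so we may use maps that are constant near finitely many given points.

Let $X$ be the space $\Sigma^0(x)$, where strips of width zero are lines. Rescale $\Sigma^0(\xi)$ by $1/\nu$ and map it to $X$ by
$$p_n(a\xi_j/\nu+it)=ax_j+it,\qquad 0\le a\le1 .$$
Let $\phi:X\to\mathbb R/\mathbb Z$ be Lipschitz and constant near the puncture. We claim that
$$\limsup\int_{\Sigma(\xi)}|\nabla(\phi\circ p_n\circ h^{-1})|^2\le\int_X|\nabla\phi|^2 .\tag{3.2}$$
On a strip with $x_j>0$, the linear part of $p_n$ tends to the identity. The map $h$ has bounded dilatation, and it is conformal outside two substrips of width $1/(4\nu)$. So the energy on this strip converges to that of $\phi$.

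On a strip with $x_j=0$, the function $\phi\circ p_n$ depends only on $t$, and $|\nabla t|^2=1+4y_j^2/k_j^2$. The relevant part of the strip has area $O(k_j/\nu)$. So its energy is $O((k_j+\log^2n)/\nu)$, which tends to $0$. This proves (3.2).

Suppose that exactly one $x_j$ vanishes. Then $X$ is a rectangular torus, and $p_n$ is an isomorphism on homology. By (3.2), any limit of the forms $\|\cdot\|^2$ is at most the form of $X$. Both have determinant $1$, so they are equal. Thus $\mathcal G(\xi)$ tends to a rectangular point.

Suppose that two coordinates vanish. Then $X$ is a punctured sphere with two points identified. Take a function on this sphere that equals $1$ near one of the two points, and $0$ near the other and near the puncture. Its energy can be made arbitrarily small. Modulo $1$ it descends to $X$, and its pull-back represents a nonzero integral class. By (3.2), $\mathcal G(\xi)$ leaves every compact subset of $\mathbb H$. ∎

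Put $\varepsilon_n=n^{-1}\log^2n$.

**Lemma 3.4.** *Let $K'\subset S$ be compact and $n$ large. For $k\in\mathcal K_n$ with $k/\nu\in K'$, and $y\in V$ with $|y|\le2\log n$, define $Y_k(y)\in V$ by*
$$\nu\,x\big(\mathcal G(k+2iy)\big)=k+2J_{k/\nu}Y_k(y).$$
*Then $Y_k$ is injective, $Y_k(y)=y+O(\varepsilon_n)$ uniformly, and the image of $Y_k$ contains $\{|y|\le\frac32\log n\}$.*

*Proof.* By Theorem 3.1, the holomorphic function $\mathcal G(\nu\xi)-\mathcal F(\xi)$ is $O(n^{-2})$ on a fixed complex neighborhood of $K'$. By Cauchy's estimate, so is its derivative on a smaller neighborhood. By (3.1), for $x_0\in K'$ and small $\eta\in V$,
$$x\big(\mathcal F(x_0+i\eta)\big)=x_0+J_{x_0}\eta+O(|\eta|^2),$$
and the derivative in $\eta$ is $J_{x_0}+O(|\eta|)$.

Take $x_0=k/\nu$ and $\eta=2y/\nu$. We get $Y_k(y)=y+O(\varepsilon_n)$ and $DY_k=I+O(n^{-1}\log n)$. The domain is convex, so $Y_k$ is injective. The last claim follows from Brouwer's theorem. ∎

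We can now locate the zeros of the pre-modular forms. For $(r,s)\in\mathbb R^2\setminus\frac12\mathbb Z^2$, put
$$\widehat Z^n_{r,s}=\prod_{a,a'\in\{0,1/2\}}Z^n_{r+a,s+a'},\qquad \lambda=\big(|\sin2\pi s|,\ |\sin2\pi r|,\ |\sin2\pi(r-s)|\big).$$

**Corollary 3.5.** *If some $\lambda_j$ vanishes, then $\widehat Z^n_{r,s}$ has no zero in $\mathcal D$. Otherwise define $y$ by (1.4). Then the zeros of $\widehat Z^n_{r,s}$ in $\mathcal D$ are exactly the points $\mathcal G(k+2iy)$, $k\in\mathcal K_n$. The zero with label $k$ lies within distance $C(\min_jk_j)^{-2}$ of $\mathcal F(k+2iy)$.*

*Proof.* By [CKL, Theorems 1.1(b) and 3.1], $\widehat Z^n_{r,s}(\tau)=0$ exactly when $E_\tau$ carries an even solution for which $(\chi(1),\chi(\tau))$ equals $(e^{-4\pi is},e^{4\pi ir})$ or its inverse. For such a character $|\chi(\omega_j)-1|=2\lambda_j$.

Conversely, $y$ determines the inscribed triangle $1,\chi(\omega_1),\chi(\omega_3)$ up to reflection. So it determines $\chi$ up to inversion. Now apply Theorems 2.4 and 3.1. ∎

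## 4. Application to the mean field equation

We identify $\mathcal D$ with $S$ through $\mathcal F$. On compact sets, $dA$ is comparable to the area $dx_1dx_2$. Note that
$$\mathcal M^R_\tau(\theta_n)=\#\{k\in(2\mathbb Z+1)^3:\ \tfrac12(\nu x-k)\in J_x\mathcal A_R\}.\tag{4.1}$$

*Proof of Theorem 1.1.* Use Theorem 2.4 to write $N_n=N_n'+N_n''$. Here $N_n'$ counts the solutions with $|y|<\log n$, and $N_n''$ counts the others.

Since $k_j\ge1$, Lemma 2.2 shows that $y\mapsto\mathcal G(k+2iy)$ is Lipschitz with an absolute constant. The area formula and Lemma 2.3(a) give
$$\int_{\mathcal D}N_n''\,dA\le C\,|\mathcal K_n|\,e^{-\pi\log n}=O(n^{2-\pi})=O(n^{-1}).$$

Let $K'\subset S$ be a compact neighborhood of $K$. For large $n$, every solution counted by $N_n'$ over $K$ has $k/\nu\in K'$. Indeed, otherwise $k/\nu$ would converge along a subsequence to a point outside $K$. Theorem 3.1 excludes a limit in $S$, and Lemma 3.3 excludes a limit in $\partial S$. Every $k$ counted in (4.1), with $R=\log n$ and $x\in K$, also lies in $\mathcal K_n$ and has $k/\nu\in K'$.

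Fix such a $k$. For $x\in K$ put
$$z=\tfrac12J_{k/\nu}^{-1}(\nu x-k),\qquad z'=\tfrac12J_x^{-1}(\nu x-k).$$
By Lemma 3.4, $k$ contributes $1$ to $N'_n(x)$ if $z\in Y_k(\mathcal A_{\log n})$, and $0$ otherwise. It contributes $1$ to (4.1) if $z'\in\mathcal A_{\log n}$, and $0$ otherwise.

If either contribution is nonzero, then $|x-k/\nu|=O(n^{-1}\log n)$. In that case both $z'$ and $Y_k^{-1}(z)$ lie within $O(\varepsilon_n)$ of $z$. So the contributions can differ only when $z$ lies within $O(\varepsilon_n)$ of $\partial\mathcal A_{\log n}$.

The map $x\mapsto z$ is affine and multiplies areas by $\nu^2/4$. By Lemma 2.3(b), the exceptional $x$ form a set of area $O(n^{-2}\varepsilon_n\log n)$. Summing over the $O(n^2)$ values of $k$ proves the theorem. ∎

The same change of variables, applied to $\mathcal A_{\log n}\setminus\mathcal A_R$, shows that for fixed $R\geq1$
$$\limsup_{n\to\infty}\int_K\big|N_n-\mathcal M^R_\tau(\theta_n)\big|\,dA\le C(K)e^{-\pi R}.\tag{4.2}$$
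Also, Lemma 2.3(a) gives
$$\int_{\mathbb T}\mathcal M_\tau=\frac12,\qquad 0\le\int_{\mathbb T}(\mathcal M_\tau-\mathcal M^R_\tau)\le Ce^{-\pi R}.\tag{4.3}$$

*Proof of Theorem 1.2.* (a) By Theorem 1.1, the series
$$\sum_n n^{-1}\big|N_n-\mathcal M_\tau^{\log n}(\theta_n)\big|$$
converges for almost every $\tau$. Kronecker's lemma then gives
$$\frac1X\sum_{n\le X}\big|N_n-\mathcal M^{\log n}_\tau(\theta_n)\big|\to0.\tag{4.4}$$
Identify $\mathbb T$ with $\mathbb R^2/\mathbb Z^2$ by the first two coordinates. For almost every $x$ there is $c>0$ such that $\operatorname{dist}(l_1x_1+l_2x_2,\mathbb Z)\ge c|l|^{-3}$ for all nonzero $l\in\mathbb Z^2$. Fix $\tau$ with both properties. The constants below may depend on $\tau$.

We first control the tentacles of the amoeba. Let $\delta=X^{-1/5}$, and let $U$ be the $\delta$-neighborhood of $J_\tau(\mathcal A_{\log X}\setminus\mathcal A_R)$. By Lemma 2.3, its area satisfies
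$$|U|\le C(e^{-\pi R}+\delta\log X).$$
Let $\beta$ be a nonnegative smooth bump of integral $1$ supported in the unit ball, and let $\beta_\delta$ be its rescaling to radius $\delta$. Let $\phi$ be the periodization of $1_U*\beta_\delta$. For $e^R\le n\le X$ we have
$$0\le\mathcal M_\tau^{\log n}-\mathcal M_\tau^R\le\phi .$$
Moreover $|\hat\phi(l)|\le|U|\,|\hat\beta(\delta l)|$. Since $\theta_n=\theta_0+nx$, summing geometric series gives
$$\frac1X\sum_{n\le X}\phi(\theta_n)\le|U|\Big(1+\frac CX\sum_{l\ne0}|l|^3|\hat\beta(\delta l)|\Big)\le C|U| .$$
Together with (4.4) this yields
$$\limsup_{X\to\infty}\frac1X\sum_{n\le X}\big|N_n-\mathcal M_\tau^R(\theta_n)\big|\le Ce^{-\pi R}.\tag{4.5}$$

The function $\mathcal M_\tau^R$ is bounded, and it is locally constant off a closed null set. By Weyl's theorem, the mean and the value distribution of $\mathcal M_\tau^R(\theta_n)$ are those of $\mathcal M_\tau^R$ on $\mathbb T$. All quantities involved are integers, so (4.5) also bounds the upper density of $\{n:N_n\ne\mathcal M^R_\tau(\theta_n)\}$. Let $R\to\infty$ and use (4.3).

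(b) Push $dA|_K$ forward by $\tau\mapsto(\tau,\theta_n(\tau))$. By the Riemann–Lebesgue lemma, these measures converge weakly to $dA|_K\otimes d\theta$. The functions $\mathcal M^R_\tau(\theta)$ and $1_{\{\mathcal M^R_\tau(\theta)=m\}}$ are bounded on $K\times\mathbb T$ and continuous almost everywhere. So their integrals converge. Now let $R\to\infty$, using (4.2) and (4.3).

(c) Since $\mathcal A$ is open, the sets $O_m=\{\mathcal M_\tau\ge m\}$ are open. We claim that none of them is empty.

Consider the ray spanned by $J_\tau(0,1,-1)$, which lies in $J_\tau\mathcal A$. If its direction is rational, then $\mathcal M_\tau(0)=\infty$. Otherwise every tail of the ray is dense in $\mathbb T$. Suppose that a small open set has $m$ disjoint lifts inside $J_\tau\mathcal A$. A distant point of the ray projects into this set and provides one more lift of its image. So $O_{m+1}\ne\emptyset$, and the claim follows by induction.

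By (4.3), $\mathcal M_\tau$ is finite almost everywhere. Hence $P_m>0$ for infinitely many $m$, and
$$0<1-P_0<\sum_mmP_m=\tfrac12 .\qquad∎$$

For Theorem 1.3 we need solutions with four sources.

**Lemma 4.1.** *Fix $\tau\in\mathcal D$ and $n_1,n_2,n_3\geq0$. Let $\theta\in\mathbb T$ satisfy $\mathcal M_\tau(\theta)\ge m$, where $m$ is a positive integer. Then $\theta$ has a neighborhood $O$ such that (1.1) has at least $m$ even solutions whenever $n_0$ is large and $\theta_{n_0}(\tau)\in O$.*

*Proof.* Put $\nu_0=2n_0+1$, $n=n_0-n_1-n_2-n_3$ and $x=x(\tau)$. If $O$ is small, there is a fixed compact set $\mathcal C\subset\mathcal A$ with the following property. Whenever $\theta_{n_0}\in O$, there are $m$ distinct odd vectors $k'$ with
$$\tfrac12(\nu_0x-k')\in J_\tau\mathcal C .$$
For large $n_0$, each $k=k'-2(n_1,n_2,n_3)$ lies in $\mathcal K_n$, and its entries are comparable to $n_0$.

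Take the spherical torus with parameters $(k,y)$ from Theorem 2.4, and put $\xi=k+2iy$. The middle edge of chain $j$ passes through the half period $\omega_j/2$, at $w_j=\xi_j/2$. Cut along each half $I$ of this edge, and insert a chain of $n_j$ copies of the sphere slit along $f(I)$. Each insertion adds $2\pi n_j$ to the angle at both ends of $I$, and the involution persists. So we obtain an even solution of (1.1) on a new marked torus. Call its modulus $\mathcal G'(k,y)$. It is continuous in $y$, since a change of $y$ is realized by shearing the strips near their boundaries.

Put $w=w_j-\xi_j/2$. The Möbius coordinate $g=e^{\pi iw}$ maps the two half edges onto $[1,\infty)$ and $(0,1]$. In the regions $|g|>2$ and $|g|<\frac12$, the insertion only adds $n_j$ sheets to a logarithmic covering. That is, it widens the strip by $2n_j$.

So outside a compact set, the modified $w$-plane is conformally the plane widened by $2n_j$. This identification extends to a quasiconformal map which commutes with the involution and does not depend on $(k,y)$. Combine it with $h$, and apply the last paragraph of Appendix A. We get
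$$d\big(\mathcal G'(k,y),\mathcal F(k'+2iy)\big)=O(n_0^{-2}).$$
As in Lemma 3.4, it follows that
$$\tfrac12J_\tau^{-1}\big(\nu_0\,x(\mathcal G'(k,y))-k'\big)=y+O(n_0^{-1})$$
uniformly on a compact neighborhood of $\mathcal C$ in $\mathcal A$. By Brouwer's theorem, $\mathcal G'(k,y)=\tau$ for some $y\in\mathcal A$.

The holonomy is still a nontrivial group of coaxial rotations. So the solution determines the graph $\{|f|=1\}$, and $k$ can be read off from this graph. Hence the $m$ solutions are distinct. ∎

*Proof of Theorem 1.3.* For $x\in S$, let $H_x\subset\mathbb T$ be the closed subgroup generated by $x$. The closure of the sequence $\theta_n(x)$ is the coset $\theta_0(x)+H_x$. Rotation by $x$ is minimal on this coset, so the sequence visits each nonempty relatively open subset with bounded gaps.

Let $\mathcal X$ be the set of $x$ for which $\mathcal M_x$ vanishes on $\theta_0(x)+H_x$. For $x\notin\mathcal X$, Lemma 4.1 gives (a). In case (b) we have $H_x=\mathbb T$. The function $\mathcal M_x$ is unbounded by the proof of Theorem 1.2(c), so Lemma 4.1 gives (b). It remains to study $\mathcal X$.

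If $x\notin\mathbb Q^3$, then $H_x$ is infinite, so it contains the image of a line of $V$. By Lemma 2.3(c), every translate of this line meets $J_x\mathcal A$. Hence $\mathcal X\subset\mathbb Q^3$.

Suppose that $Dx\in\mathbb Z^3$ for a positive integer $D$. Then the functions $\cos(2\pi Dw_j)$ on the strips of $\Sigma^0(x)$ fit together to a meromorphic function on the torus. Its critical values lie in $\{1,-1,\infty\}$. By Belyi's criterion the torus is defined over $\overline{\mathbb Q}$, as observed in [MP].

Finally, suppose that distinct points $x^l\in\mathcal X$ converge to $x\in S$. The orders of the groups $H_{x^l}$ tend to infinity, so these groups contain nonzero elements tending to $0$. Pass to a subsequence along which the directions of these elements converge. Their multiples then approximate every point on the image of some line through $0$.

The translate of this line by $\theta_0(x)$ meets the image of $J_x\mathcal A$. Since $\mathcal A$ is open and $J$ is continuous, $\theta_0(x^l)+H_{x^l}$ meets the image of $J_{x^l}\mathcal A$ for large $l$. This contradicts $x^l\in\mathcal X$. ∎

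## Appendix A. Proof of Theorem 3.1

We write a flat cone of angle $p\pi$ as the $\zeta$-plane, with distance $|w|=|\zeta|^{p/2}$ to the vertex.

**Lemma A.1.** *Let $p\in\{2,3\}$. Let $\mu\,d\bar\zeta/d\zeta$ be invariant under rotation through $2\pi/p$, with $\|\mu\|_\infty<1$ and $\mu=O(e^{-\pi|w|})$. For large $\varrho$ there is a quasiconformal homeomorphism of $\mathbb C$ which is the identity on $\{|w|\ge\varrho\}$ and has Beltrami coefficient $\mu+O(\varrho^{-2})$, uniformly on $\mathbb C$.*

*Proof.* Let $\mu_0$ equal $\mu$ on $\{|w|<\varrho/8\}$ and $0$ elsewhere. Let $\Psi$ be the principal solution of $\bar\partial\Psi=\mu_0\partial\Psi$ (see [Ah]). Then
$$\Psi(\zeta)=\zeta+\frac1\pi\int_{\mathbb C}\frac{\bar\partial\Psi(v)}{\zeta-v}\,d^2v .$$
The Beurling transform is an isometry of $L^2$, so
$$\|\partial\Psi-1\|_2=\|\bar\partial\Psi\|_2\le\frac{\|\mu\|_2}{1-\|\mu\|_\infty}.$$
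Write $\bar\partial\Psi=\mu_0+\mu_0(\partial\Psi-1)$. The decay of $\mu$ and the Cauchy–Schwarz inequality give
$$\int(1+|v|)\,|\bar\partial\Psi|\,d^2v\le C,$$
with $C$ independent of $\varrho$.

By uniqueness, $\Psi$ commutes with the rotation. For $p=3$ this forces the coefficient of $1/\zeta$ at infinity to vanish, that is, $\int\bar\partial\Psi=0$. In both cases we obtain
$$|\Psi(\zeta)-\zeta|\le C|\zeta|^{1-p}\qquad\text{for }|w|\ge\varrho/4 .$$
Cauchy's estimate then gives $|\Psi'-1|\le C|\zeta|^{-p}=O(\varrho^{-2})$ for $|w|\ge\varrho/2$.

Choose a cutoff $\beta$ equal to $1$ on $\{|w|\le\varrho/2\}$ and to $0$ on $\{|w|\ge\varrho\}$, with $|\nabla\beta|\le C/|\zeta|$. Put
$$\widetilde\Psi=\zeta+\beta\,(\Psi-\zeta).$$
On the transition annulus, $D\widetilde\Psi=I+O(\varrho^{-2})$. So $\widetilde\Psi$ is quasiregular and equal to the identity near infinity, and it is therefore a homeomorphism. Its Beltrami coefficient is $\mu_0+O(\varrho^{-2})$. Finally, $\mu-\mu_0=O(e^{-\pi\varrho/8})$. ∎

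*Proof of Theorem 3.1.* For bounded $\varrho$ the claim follows from Lemma 2.1 and (iii). Let $\varrho$ be large.

The flat discs of radius $\varrho/5$ about the two zeros of $\Sigma^0(\xi)$ are embedded and disjoint. Each is a union of three half discs in the strips. On each of them the Beltrami coefficient of $h$ is that of Lemma 2.1, and outside them it is $O(e^{-\pi\varrho/5})$.

Apply Lemma A.1 with $p=3$ and radius $\varrho/5$ in each disc, and extend by the identity. This gives a self-map $\widetilde\Psi$ of $\Sigma^0(\xi)$ which preserves the marking. Its Beltrami coefficient differs from that of $h$ by $O(\varrho^{-2})$. Hence
$$h\circ\widetilde\Psi^{-1}:\Sigma^0(\xi)\to\Sigma(\xi)$$
has dilatation $1+O(\varrho^{-2})$, and (iii) proves the theorem. ∎

In the situation of Lemma 4.1, the comparison map from $\Sigma^0(k'+2iy)$ has up to three further Beltrami coefficients. Each is fixed, compactly supported near the center of a strip, and invariant under rotation through $\pi$. The discs of radius $\varrho/5$ about these centers are disjoint from each other and from the two discs above. Applying Lemma A.1 with $p=2$ in them gives the same bound $O(\varrho^{-2})$, with a constant depending on $n_1,n_2,n_3$.
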